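# A natural Riemannian metric and connection on every sub-Riemannian manifold of bounded step

Claude

*Autonomous unpublished manuscript*

**Abstract.** For each dimension and each bound on the step, we construct a Riemannian metric naturally associated with every sub-Riemannian structure. It depends on a finite jet of the structure and is smooth across singular points. We do not assume constant symbol, equiregularity or constant rank. This gives a natural connection, volume and sub-Laplacian, and in constant rank a natural complement and Riemannian extension. It reduces the equivalence problem to that of a Riemannian metric with one tensor field, and gives a complete set of scalar invariants for analytic germs. The bound on the step cannot be dropped.

## 1. Introduction

A *sub-Riemannian structure* on an $n$-manifold $M$ is a cometric $h\in\Gamma(S^2TM)$ that locally has the form
$$h=h_X=\sum_{a=1}^m X_a\otimes X_a ,$$
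where the smooth vector fields $X_a$ and their iterated brackets span $TM$. We call $X=(X_1,\dots,X_m)$ a *frame*. Its members need not be independent. The structure has *step $\le s$* if each point has a local frame whose brackets of length $\le s$ span. On a compact manifold the step is always bounded. If $h$ has constant rank, it is the dual of a metric $g_E$ on the distribution $E=\operatorname{im}h$.

The main obstacle in the equivalence problem for these structures is the lack of a Levi-Civita connection. The best general results so far are the following.

* **Constant symbol.** Suppose the structure is equiregular and all its tangent cones are isometric. Morimoto [Mor] constructed a canonical Cartan connection. Grong [G] expressed it as a grading of $TM$ and a compatible affine connection. Grong and Slovák [GS] gave another normalization.
* **Varying symbol.** Hladky [H] constructed an intrinsic complement and Riemannian extension for equiregular structures satisfying a nondegeneracy condition. Beschastnyi, Cattafi and Mestre [BCM] describe the removal of the constant symbol hypothesis as a long-standing problem, and study the corank one case using Lie groupoids.
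* **Singular points.** Here even Popp's volume [Mon] is undefined. Complete invariants are known in special cases, such as generic almost-Riemannian surfaces [BCG].

Of intrinsic Riemannian extensions, Boscain, Neel and Rizzi [BNR, §1.3] write that "in general they are not known" and that "it is believed that they do not exist". We show that they exist.

**Theorem A.** *Fix $n$ and $s$. There are an integer $k$ and a rule assigning a smooth Riemannian metric $G(h)$ to every $n$-dimensional sub-Riemannian manifold $(M,h)$ of step $\le s$, such that:*

1. *$G(\varphi_*h)=\varphi_*G(h)$ for every diffeomorphism $\varphi$;*
2. *$G(h)_x$ depends only on the $k$-jet of $h$ at $x$;*
3. *for each $m$, the coefficients of $G(h_X)_x$ in a chart are $C^\infty$ functions of the $k$-jet of $(X_1,\dots,X_m)$ at $x$.*

Thus $G$ varies smoothly even in families where the rank, growth vector or symbol changes. Its Levi-Civita connection, its volume, and the sub-Laplacian of that volume are natural and smooth on all of $M$.

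**Theorem B.** *Every constant rank structure $(E,g_E)$ of step $\le s$ has a natural complement $TM=E\oplus E'$, a natural Riemannian extension $\bar g$, and a natural affine connection for which $E$, $E'$ and $\bar g$ are parallel. All depend smoothly on a finite jet of the structure. If $E=TM$, the connection is that of Levi-Civita. If $E$ is equiregular, there is also a natural grading of $TM$ splitting its flag, with a natural connection preserving $\bar g$ and the grading.*

In constant rank, $G$ can be given by a closed integral formula, (6.2) below.

By *curvature invariants* of $h$ we mean the complete $G$-contractions of tensor products of the tensors $\nabla^iR$ and $\nabla^jh$, $i,j\ge0$. Here $\nabla$ and $R$ are the Levi-Civita connection and curvature of $G(h)$. These invariants are smooth functions on $M$.

**Theorem C.** *Let $(M,h)$ and $(M',h')$ be connected, of dimension $n$ and step $\le s$.*

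1. *The distance-preserving homeomorphisms $M\to M'$ are exactly the Riemannian isometries $(M,G(h))\to(M',G(h'))$ that carry $h$ to $h'$.*
2. *The germs at $p\in M$ and $p'\in M'$ are formally isometric if and only if their curvature invariants have the same values at $p$ and $p'$. For real-analytic germs, this holds if and only if they are isometric.*

Smoothness of distance-preserving maps was proved on the equiregular set by Capogna and Le Donne [CL]. Its extension to all points, needed for part 1, is a short consequence of a theorem of Agrachev.

The rule $G$ is not unique, and we do not compute $k$. Section 8 shows that $k$ must grow with $s$, that no continuous local rule works for all steps at once, and that the volume of $G$ cannot in general be homogeneous under rescaling of $h$. The connection in Theorem B cannot in general preserve the bracket of the symbol, since that forces constant symbol [G, §4.2].

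**Outline.** The main point is a compactness statement, Theorem 5.1. Roughly, if a structure has bounded jets and is uniformly bracket generating in each of two charts, then the differential of the transition map is bounded. In §3 we construct polynomial invariants of jets from the normal geodesic flow. In §4 we prove compactness for polynomial structures by following geodesics for a definite time. In §5 we pass to arbitrary jets by a continuity argument in the scale. Averaging then produces $G$.

## 2. Preliminaries

The integers $n$ and $s$ are fixed. Normal geodesics are the trajectories of the Hamiltonian $H(x,p)=\frac12h_x(p,p)$, and $\exp_x$ is their time-one projection. We use three known results.

**(T1)** (Agrachev [A]; see [ABB, Ch. 11] for the rank-varying, local version.) Suppose the closed ball of radius $\rho$ about $x$ is compact. There is an open dense subset $\Sigma_x$ of the open ball with the following properties. Each $y\in\Sigma_x$ is reached by a unique minimizer $t\mapsto\exp_x(t\lambda)$. The covector $\lambda=\lambda(y)$ is a regular point of $\exp_x$ and depends smoothly on $y$. The squared distance is smooth near $(x,y)$, and the differential of $\frac12\operatorname{dist}(\cdot,y)^2$ at $x$ is $-\lambda$.

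**(T2)** (Krener [K]; see also the proof of Chow's theorem in [ABB, Ch. 3].) Let $X$ be bracket generating near $z$, and let $\delta>0$. For suitable indices, the map $t\mapsto e^{t_nX_{a_n}}\circ\dots\circ e^{t_1X_{a_1}}(z)$ is a local diffeomorphism at some point with $\sum|t_i|<\delta$.

**(T3)** (See [BCR, Ch. 2].) An unbounded semialgebraic set contains a semialgebraic curve tending to infinity. For small $\varepsilon>0$, a semialgebraic function $f(\varepsilon)$ is either zero or asymptotic to $c\varepsilon^q$ with $c\ne0$. We write $\operatorname{ord}f=q$ and $\operatorname{ord}0=\infty$.

### Rescaled charts

We use a jet version of the scaling of Nagel, Stein and Wainger [NSW]; see also [St].

Let $X$ be the germ of a frame at $0\in\mathbb R^n$. For a word $I=(a_1,\dots,a_l)$ put $X_I=[X_{a_1},[\dots,X_{a_l}]]$ and $|I|=l$. All words have length $\le s$. A *list* $\beta=(I_1,\dots,I_n)$ has weights $w_i=|I_i|$, total weight $|\beta|=\sum w_i$, and determinant
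$$\Delta_\beta(X)=|\det(X_{I_1}(0),\dots,X_{I_n}(0))|.$$
A family of frames, with $m$ fixed, is *bounded* if each Taylor coefficient is bounded on the family and $\max_\beta\Delta_\beta$ is bounded away from zero.

If $\Delta_\beta\neq0$ and $r>0$, put
$$\Phi_{\beta,r}(u)=\exp\Big(\sum_i r^{w_i}u_iX_{I_i}\Big)(0),\qquad X^{\beta,r}=\Phi_{\beta,r}^*(rX).$$
Then
$$(X^{\beta,r})_{I_i}(0)=\partial_i. \tag{2.1}$$
Moreover, the coefficient of the monomial $u^\alpha\partial_i$ in $X_a^{\beta,r}$ is $r^e$ times its coefficient in $X_a^{\beta,1}$, where
$$e=1+w\cdot\alpha-w_i. \tag{2.2}$$
We call $e$ the *exponent* of the monomial. We say that $\beta$ is *$c$-optimal at scale $r$* if $r^{|\beta|}\Delta_\beta\ge c\,r^{|\gamma|}\Delta_\gamma$ for all lists $\gamma$.

**Lemma 2.1.** *Fix a bounded family and $c>0$. Each Taylor coefficient of $X^{\beta,r}$ is bounded uniformly over $X$ in the family, $0<r\le1$, and lists $\beta$ that are $c$-optimal at scale $r$.*

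*Proof.* We have $[X_I,X_J]=\sum_{|K|\le|I|+|J|}c_{IJ}^KX_K$, where the functions $c_{IJ}^K$ have bounded Taylor coefficients. If $|I|+|J|\le s$, this follows from the Jacobi identity. Otherwise, apply Cramer's rule to a list of maximal determinant.

Put $Z_I=r^{|I|}X_I$ and $U_i=Z_{I_i}$. Call a function $f$ *tame* if each derivative $Z_{J_1}\cdots Z_{J_l}f(0)$, $l\ge0$, is uniformly bounded. Then $[Z_I,Z_J]=\sum\tilde c_{IJ}^KZ_K$, with tame coefficients $\tilde c_{IJ}^K=r^{|I|+|J|-|K|}c_{IJ}^K$.

Write $Z_I=\sum_ib_I^iU_i$. Cramer's rule gives $|b_I^i(0)|\le1/c$. Bracketing with $Z_J$ gives
$$Z_Jb_I^i=\sum_K\tilde c_{JI}^Kb_K^i-\sum_{l,K}b_I^l\,\tilde c_{JI_l}^K\,b_K^i .$$
By induction the $b_I^i$ are tame. Hence so are the functions $f_{ij}^l$ defined by $[U_i,U_j]=\sum f_{ij}^lU_l$.

Let $\Phi=\Phi_{\beta,r}$. The Taylor series of $f\circ\Phi$ is $\sum_l(\sum_iu_iU_i)^lf(0)/l!$, so its coefficients are bounded when $f$ is tame. Let $\omega^l$ be the coframe dual to the $\Phi^*U_i$, and let $\mathcal R=\sum u_i\partial_i$. Since $\omega^l(\mathcal R)=u_l$, Cartan's formula gives
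$$\mathcal L_{\mathcal R}\omega^l=du_l-\sum_{i,j}(f_{ij}^l\circ\Phi)\,u_i\,\omega^j .$$
On one-forms with coefficients homogeneous of degree $q$, the operator $\mathcal L_{\mathcal R}$ is multiplication by $q+1$. So this equation bounds the Taylor coefficients of $\omega^l$ recursively. As $\omega^l(0)=du_l$, those of $\Phi^*U_i$ are bounded too. Finally, $X_a^{\beta,r}=\sum_i(b_a^i\circ\Phi)\,\Phi^*U_i$. ∎

A *model* is a frame on $\mathbb R^n$ with polynomial coefficients of degree $<s$ and with step $\le s$ at $0$. A formal frame that satisfies (2.1) and contains only monomials of exponent $\le0$ is a model.

Suppose $\beta$ has least total weight among the lists with $\Delta_\beta\ne0$. Then it is $c$-optimal at all small scales, for some $c>0$. By Lemma 2.1 and (2.2), no monomial of negative exponent occurs in $X^{\beta,1}$. As $r\to0$, the frame $X^{\beta,r}$ therefore converges coefficientwise to a model $\hat X$, its *nilpotent approximation*.

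## 3. Normal charts and polynomial invariants

In this section $h$ is any germ at $0\in\mathbb R^n$ of a symmetric contravariant 2-tensor, unless stated otherwise. Local diffeomorphisms fix $0$.

### 3.1. The Jacobi curve

Consider the Hamiltonian trajectory with $x(0)=0$, $p(0)=\lambda$, and put
$$A(t)=\frac{\partial x(t)}{\partial x(0)},\qquad Q(t)=\frac{\partial x(t)}{\partial p(0)},\qquad S_\lambda(t)=A(t)^{-1}Q(t).$$
Then $S_\lambda(0)=0$. The Taylor coefficients of $S_\lambda$ are polynomials in $\lambda$ and the Taylor coefficients of $h$.

Change coordinates by $\varphi$ with $d\varphi(0)=1$, and put $C=\sum_i\lambda_i\,d^2\varphi^i(0)$. Tangent vectors at $(0,\lambda)$ transform by
$$(\delta x,\delta p)\mapsto(\delta x,\ \delta p-C\,\delta x). \tag{3.1}$$
With $J(t)=d\varphi(x(t))$, it follows that
$$A\mapsto J(A+QC),\qquad Q\mapsto JQ,\qquad S\mapsto S^C:=(1+SC)^{-1}S. \tag{3.2}$$
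A linear change $g$ replaces $S$ by $gSg^T$ at the corresponding covector. Replacing $h$ by $r^2h$ replaces $S(t)$ by $S(r^2t)$. None of these operations changes the order of vanishing of $\det S$ at $t=0$.

**Lemma 3.1.** *There is an integer $d=d(n,s)\ge1$ such that, for every sub-Riemannian germ of step $\le s$, $\det S_\lambda$ vanishes to order $\le d$ for all $\lambda$ in a nonempty open set.*

*Proof.* Write $\det S_\lambda=\sum_jc_j(h,\lambda)t^j$. Restrict the polynomials $c_j$ to the finite-dimensional space of pairs $(h,\lambda)$ with $h$ polynomial of degree $\le2s-2$. By Hilbert's basis theorem, the ideal they generate is generated by $c_0,\dots,c_d$ for some $d\ge 1$.

Let $X$ have step $\le s$. By (T1), the exponential map of $\hat X$ has a regular point $\lambda$, so $\det Q(1)\ne0$ there. By analyticity the Taylor series of $\det Q$ is nonzero. Thus $c_j(h_{\hat X},\lambda)\ne0$ for some $j\le d$. By continuity the same holds for $X^{\beta,r}$ with $r$ small, and for nearby covectors. The invariance just noted transfers the conclusion to $X$. ∎

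### 3.2. A regularized constant term

By (3.2), $(S^C)^{-1}=S^{-1}+C$. So the constant term of the Laurent series $S^{-1}$ transforms like a Christoffel symbol. This underlies the derivative curve of Agrachev and Zelenko [AZ]. That term can be discontinuous where the order of the pole jumps, so we replace it by a least-squares version.

**Lemma 3.2.** *There are a polynomial $D(S)$ and a matrix-valued rational function $\Gamma(S)$ with denominator $D$, both in finitely many coefficients of $S\in t\,\mathrm{Mat}_n(\mathbb R[[t]])$, such that*
$$D(S^C)=D(S),\qquad \Gamma(S^C)=\Gamma(S)+C .$$
*Moreover, $D(S)\ne0$ whenever $\det S$ vanishes to order $\le d$.*

*Proof.* Consider pairs $z=(a,y)$ of $\mathbb R^n$-valued polynomials with $\deg a<d$ and $\deg y\le2d$. Use the Euclidean norm on coefficients, and put
$$L_Sz=a+Sy\pmod{t^{2d+1}},\qquad \Pi z=\Big(a,\sum_{j>d}y_jt^j\Big),\qquad D(S)=\det\begin{pmatrix}\Pi&L_S^T\\ L_S&0\end{pmatrix}.$$
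Since $\Pi$ is an orthogonal projection, $D(S)\ne0$ exactly when $L_S$ is onto and $\ker L_S\cap\ker\Pi=0$. In that case, for each $b\in\mathbb R^n$, the problem
$$\text{minimize }|\Pi z|^2\quad\text{subject to}\quad L_Sz=t^db$$
has a unique solution $(a,y)$. By Lagrange multipliers and Cramer's rule, this solution is linear in $b$ and rational in $S$ with denominator $D$. Define $\Gamma(S)b=y_d$.

Suppose $\det S$ vanishes to order $\le d$, so that $t^dS^{-1}$ has no pole. Then every multiple of $t^d$ has the form $Sy$, so $L_S$ is onto. If $z\in\ker L_S\cap\ker\Pi$, then $a=0$, $\deg y\le d$ and $Sy\equiv0$ modulo $t^{2d+1}$. Multiplying by $t^dS^{-1}$ gives $y\equiv0$ modulo $t^{d+1}$, so $y=0$. Hence $D(S)\ne0$.

Next, $L_{S^C}=UL_ST$, where $U$ is multiplication by $(1+SC)^{-1}$ and $T(a,y)=(a,y+Ca)$. Both $U$ and $T$ have determinant one, and $T^T\Pi T=\Pi$. Thus $D(S^C)=D(S)$.

Finally, modulo $t^{2d+1}$,
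$$a+S^Cy'\equiv t^db\iff a+S\,(y'+Ca-t^dCb)\equiv t^db .$$
The substitution $y=y'+Ca-t^dCb$ leaves $\Pi z$ unchanged, so it matches the two minimizers. It gives $y'_d=y_d+Cb$. ∎

### 3.3. Normal charts

Let $\mathcal A$ be the algebra of polynomials in the Taylor coefficients of $h$ that are invariant under all $\varphi$ with $d\varphi(0)=1$. By Lemma 3.2,
$$\mathfrak D(h)=\prod_{i=1}^nD(S_{dx^i})\in\mathcal A .$$

Let $\theta=(\theta^1,\dots,\theta^n):T_xM\to\mathbb R^n$ be a coframe. Choose a chart centred at $x$ with differential $\theta$, and let $\mathfrak D(\theta)$ be the value of $\mathfrak D$ in this chart. If $\mathfrak D(\theta)\ne0$ and $u\in\mathbb R^n$, define a tangent vector $B_u(\theta)$ to the coframe bundle, in the same chart, by
$$\dot x=u,\qquad\dot\theta^i=-\Gamma(S_{dx^i})\,u .$$
By (3.1), (3.2) and Lemma 3.2, it does not depend on the chart.

In a fixed coordinate system we may compute $B_u(\theta)$ using the affine chart $x'\mapsto\theta(x'-x)$. Its components are then universal polynomials in $u$, the entries of $\theta^{\pm1}$, the derivatives of $h$ at $x$, and $1/\mathfrak D(\theta)$. In particular, $B_u$ is a smooth vector field on $\{\mathfrak D\ne0\}$, linear in $u$, and analytic if $h$ is.

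Let $\pi$ be the projection of the coframe bundle. Define the *normal chart*
$$\kappa_\theta(u)=\pi\big(e^{B_u}\theta\big),\qquad d\kappa_\theta(0)=\theta^{-1}.$$
The construction commutes with diffeomorphisms. For a germ with $\mathfrak D(h)\ne0$, write $\kappa_h$ for the normal chart at the standard coframe $\theta_0$.

The Taylor series of $\kappa_h$ is $\sum_j(B_u^jx)(\theta_0)/j!$. Its coefficients, and therefore those of $\kappa_h^*h$, are polynomials in the Taylor coefficients of $h$ and $1/\mathfrak D(h)$. Also, $\kappa_h^*h$ is unchanged when $h$ is replaced by $\varphi_*h$ with $d\varphi(0)=1$. Consequently,
$$\text{each Taylor coefficient of }\kappa_h^*h\text{ has the form }P/\mathfrak D^j\text{ with }P\in\mathcal A. \tag{3.3}$$
Here we take $P$ divisible by $\mathfrak D$, so that it is also invariant on $\{\mathfrak D=0\}$.

### 3.4. A finite system of invariants

The group $\mathrm{GL}_n=\mathrm{GL}_n(\mathbb R)$ and the rescalings $h\mapsto r^2h$ act on $\mathcal A$ without raising degree or jet order. So each finite subset of $\mathcal A$ lies in a finite-dimensional subspace stable under both. Fix such a subspace containing:

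* $\mathfrak D$, and the numerators in (3.3) of all coefficients of order $\le2s$;
* finitely many invariants whose agreement on two polynomial tensors $h,h'$ of degree $\le2s-2$ forces the agreement of all elements of $\mathcal A$.

The second set exists by Hilbert's basis theorem, applied to the ideal generated by the polynomials $P(h)-P(h')$, $P\in\mathcal A$.

Let $V$ be the dual of this subspace, and let $\tau(h)\in V$ be evaluation at $h$. Fix $k\ge s$ such that $\tau$ depends only on the $k$-jet, and write $\tau(X)=\tau(h_X)$. For all $\varphi$, all $g\in\mathrm{GL}_n$ and all $r>0$,
$$\tau(\varphi_*h)=d\varphi(0)\,\tau(h),\qquad \tau(h')=g\tau(h)\ \Longrightarrow\ \tau(r^2h')=g\tau(r^2h). \tag{3.4}$$

**Proposition 3.3.** *Let $h,h'$ be sub-Riemannian germs of step $\le s$.*

1. *If $\tau(h')=g\tau(h)$, there is $\varphi$ with $d\varphi(0)=g$ such that $\varphi^*h'$ and $h$ have the same $2s$-jet.*
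2. *If in addition $h,h'$ come from models, $\varphi$ can be chosen with $\varphi^*h'=h$.*
3. *If $h,h'$ are analytic and formally isometric, they are isometric.*

*Proof.* After a linear change of $h$, we may assume $g=1$ in parts 1 and 2, and that the formal isometry has differential $1$ in part 3. The open set in Lemma 3.1 contains a basis. So after applying one linear map to both germs, we have $\mathfrak D(h)=\mathfrak D(h')\ne0$.

Put $\varphi=\kappa_{h'}\circ\kappa_h^{-1}$. Part 1 follows from (3.3) and the choice of $\tau$. In parts 2 and 3, all elements of $\mathcal A$ agree on $h$ and $h'$. Hence the analytic germs $\kappa_h^*h$ and $\kappa_{h'}^*h'$ have the same Taylor series, and are equal. ∎

## 4. Compactness for models

**Proposition 4.1.** *For a bounded family of models, the set of $g\in\mathrm{GL}_n$ such that $\tau(X)=g\tau(X')$ for some $X,X'$ in the family is bounded.*

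*Proof.* Otherwise there are convergent sequences of models $X_j\to X$ and $X_j'\to X'$, with cometrics $h_j$ and $h_j'$, such that $\tau(X_j)=g_j\tau(X'_j)$ and $|g_j|\to\infty$. The limits are models. By Proposition 3.3 there is an isometry germ from $h_j'$ to $h_j$ with differential $g_j$. We have no control over the size of its domain.

Fix a closed ball $B_0$ about $0$ near which $X$ and $X'$ are bracket generating. For any frame, Hamilton's equations read
$$\dot x=\sum v_aX_a,\qquad\dot p=-\sum v_a(dX_a)^Tp,\qquad\sum v_a^2=2H,$$
where $v_a=p\cdot X_a$. Hence there are $\rho>0$ and $C_0$, common to all our frames, with the following property. Every trajectory from $x(0)=0$ with $2H<\rho^2$ exists on $[0,1]$, stays over $B_0$, and satisfies
$$|p(0)|\le C_0|p(1)|. \tag{4.1}$$
For covectors at $0$ with $h_j(\lambda,\lambda)<\rho^2$, put
$$\mathcal E_j(\lambda)=\exp_0^{h_j}(\lambda),\qquad\mathcal E_j'(\lambda)=\exp_0^{h_j'}(g_j^T\lambda).$$
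Both are defined, since $h_j'(g_j^T\lambda,g_j^T\lambda)=h_j(\lambda,\lambda)$.

**Step 1. Every regular point of $\mathcal E_j$ is a regular point of $\mathcal E'_j$, and there $\mathcal E_j^*h_j=(\mathcal E_j')^*h_j'$.**

For this step, change coordinates for $h_j'$ linearly so that $g_j=1$. Let $A,Q$ and $A',Q'$ be the matrices of §3.1 along the two trajectories. They are analytic on $[0,1]$, and $Q(1)=d\mathcal E_j(\lambda)$ is invertible.

Put $W=Q^{-1}A$. By (3.2), there is a constant matrix $C$ such that
$$A'=Q'(W+C)$$
for small $t>0$. By meromorphic continuation, this also holds near $t=1$. The matrix $(A'\ Q')$ has rank $n$, being part of the differential of a flow. Therefore $Q'(1)$ is invertible, and $W'=(Q')^{-1}A'$ equals $W+C$ near $t=1$.

Put $P=\partial p(t)/\partial p(0)$ and $N=\partial p(t)/\partial x(0)$. The variational equations give $\dot A=aA+hN$ and $\dot Q=aQ+hP$ for some matrix $a(t)$, where $h=h_j(x(t))$. Since the flow is symplectic, $Q^TP=P^TQ$ and $P^TA-Q^TN=1$. Hence
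$$\dot W=Q^{-1}h\,(N-PQ^{-1}A)=-Q^{-1}hQ^{-T}.$$
Thus $-\dot W(1)$ is the value of $\mathcal E_j^*h_j$ at $\lambda$. The same computation applies to $W'$, and $\dot W'(1)=\dot W(1)$.

**Step 2. Let $\lambda_0$ be a regular point of $\exp_0^{h_X}$ with $h_X(\lambda_0,\lambda_0)<\rho^2$, and let $O$ be a small neighbourhood of $\lambda_0$. Along a subsequence there are $\lambda_j\in O$ with $g_j^T\lambda_j$ bounded.**

The maps $\mathcal E_j$ converge smoothly to $\exp_0^{h_X}$ on $O$. So, for large $j$, they have smooth right inverses $\iota_j:B\to O$ on a fixed ball $B$, with centre $y$ say. By Step 1, $F_j=\mathcal E_j'\circ\iota_j:B\to B_0$ is a local diffeomorphism with $F_j^*h_j'=h_j$.

The frame $\tilde X_j=F_j^*X_j'$ has cometric $h_j$, so its vector fields are uniformly bounded on $B$. Choose $\delta>0$ such that every concatenation of their flows, starting at $y$ and of total time less than $\delta$, stays in $B$.

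Pass to a subsequence with $F_j(y)\to z\in B_0$. Apply (T2) to $X'$, $z$ and $\delta$. Let $\Psi_j(t)$ be the resulting composition of flows for the frame $X_j'$, starting at $F_j(y)$. Let $\tilde\Psi_j(t)$ be the same composition for $\tilde X_j$, starting at $y$. Then $F_j\circ\tilde\Psi_j=\Psi_j$.

For large $j$, the maps $\Psi_j$ have smooth right inverses $\sigma_j$ on a fixed ball $B'$, with values in $\{\sum|t_i|<\delta\}$. Therefore
$$\Lambda_j=\iota_j\circ\tilde\Psi_j\circ\sigma_j:B'\to O\qquad\text{satisfies}\qquad\mathcal E_j'\circ\Lambda_j=\mathrm{id}.$$

The functions $f_j=\frac12h_j|_0(\Lambda_j,\Lambda_j)$ are uniformly bounded on $B'$. The time-$t$ Hamiltonian flow pulls $p\,dx$ back to $p\,dx+t\,dH$. It follows that $df_j(x)$ is the terminal covector of the $h_j'$-trajectory with initial covector $g_j^T\Lambda_j(x)$.

Add to $f_j$ a large fixed multiple of the squared Euclidean distance from the centre of $B'$. The sum has an interior minimum $x_j$, so $df_j(x_j)$ is bounded. By (4.1), $\lambda_j=\Lambda_j(x_j)$ has the required property.

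**Conclusion.** By (T1), the covectors $\lambda_0$ allowed in Step 2 form a nonempty open set. Choose a basis in this set, and apply Step 2 successively to small neighbourhoods of its members. Along a subsequence, $g_j^T$ is bounded on a basis that stays close to a fixed basis. This contradicts $|g_j|\to\infty$. ∎

## 5. Compactness for arbitrary jets

Let $\mathcal U_m$ be the space of $k$-jets at $0$ of frames with $m$ members and step $\le s$. We represent jets by polynomials of degree $\le k$. Compact subsets of $\mathcal U_m$ are then bounded families.

**Theorem 5.1.** *For every compact $\mathcal K\subset\mathcal U_m$, the set*
$$\{g\in\mathrm{GL}_n:\ \tau(X')=g\tau(X)\text{ for some }X,X'\in\mathcal K\}$$
*is compact.*

*Proof.* The set is closed in $\mathrm{GL}_n$ and invariant under inversion, so it suffices to show that it is bounded. Enlarge $\mathcal K$ to a compact semialgebraic subset of $\mathcal U_m$. If the set is unbounded, (T3) gives semialgebraic curves $X(\varepsilon),X'(\varepsilon)\in\mathcal K$ and $g(\varepsilon)$ with
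$$\tau(X')=g\tau(X),\qquad|g(\varepsilon)|\to\infty\quad(\varepsilon\to0).$$
We compare the two structures at the scales $r=\varepsilon^a$, $a\ge0$.

Call $\beta$ *optimal for $X$ at $a$* if it minimizes $a|\beta|+\operatorname{ord}\Delta_\beta(X(\varepsilon))$. It is then $c$-optimal at scale $\varepsilon^a$ for small $\varepsilon$, with $c>0$ independent of $\varepsilon$. There are finitely many lists. So $[0,\infty)$ is a finite union of closed intervals of positive length, on each of which fixed lists $\beta$ and $\beta'$ are optimal for $X$ and $X'$ respectively.

For such lists, with weights $w$ and $w'$, put
$$\Theta(r)=d\Phi'_{\beta',r}(0)^{-1}\,g\,d\Phi_{\beta,r}(0).$$
Its entries are $\Theta(r)_{ij}=r^{w_j-w_i'}\Theta_{ij}$, where $\Theta=\Theta(1)$ is semialgebraic in $\varepsilon$. By (3.4),
$$\tau\big((X')^{\beta',r}\big)=\Theta(r)\,\tau\big(X^{\beta,r}\big). \tag{5.1}$$

Call $a$ *matched* if $\Theta(\varepsilon^a)$ and its inverse stay bounded as $\varepsilon\to0$. This does not depend on which optimal lists are used: by Cramer's rule, the transition matrices between the rescaled bases of two optimal lists are bounded. On each of our intervals, being matched means that
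$$\operatorname{ord}\Theta_{ij}+a(w_j-w_i')\ge0\quad\text{for all }i,j, \tag{5.2}$$
together with the analogous inequalities for $\Theta^{-1}$. Hence the matched set is closed.

The number $0$ is not matched. Indeed, for lists optimal at $0$, the differentials $d\Phi_{\beta,1}(0)$ and $d\Phi'_{\beta',1}(0)$ and their inverses are bounded, while $g$ is not. The next two steps therefore give a contradiction.

**Step 1. All sufficiently large $a$ are matched.**

Take lists $\beta,\beta'$ that are optimal on the last interval $[a_0,\infty)$. They have least total weight among the lists with nonzero determinant. So they are $c$-optimal at every scale $0<r\le\varepsilon^{a_0}$, with a single $c$.

Fix $\varepsilon$ and let $r\to0$. The rescaled frames converge to their nilpotent approximations $\hat X(\varepsilon)$ and $\hat X'(\varepsilon)$. By Lemma 2.1 and (2.1), these form a bounded family of models as $\varepsilon$ varies.

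We claim that $\Theta(r)$ and $\Theta(r)^{-1}$ contain no negative powers of $r$. Take $\varphi$ from Proposition 3.3(1), and put $X''=(\varphi\circ\Phi_{\beta,1})^*X'$. The cometrics of $X''$ and $X^{\beta,1}$ have the same $2s$-jet.

Give $u^\alpha$ the weight $w\cdot\alpha$. The $i$-th components of the fields $X_a^{\beta,1}$ contain only monomials of weight $\ge w_i-1$. So the $(i,i)$ entry of their cometric contains only monomials of weight $\ge2w_i-2$. Monomials of smaller weight have degree $<2s$, so the same is true of $\sum_a\big((X_a'')^i\big)^2$. The terms of lowest weight in a sum of squares of real series cannot cancel. Hence each $(X''_a)^i$ contains only monomials of weight $\ge w_i-1$.

It follows that a bracket of length $l$ of the $X_a''$ has no $\partial_i$ component at $0$ when $w_i>l$. The columns of $\Theta^{-1}$ are the values at $0$ of the brackets of $X''$ listed in $\beta'$. Thus $(\Theta^{-1})_{ij}=0$ when $w_i>w'_j$. This proves the claim for $\Theta(r)^{-1}$. Exchanging $X$ and $X'$ proves it for $\Theta(r)$.

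Consequently $\Theta(r)$ has an invertible limit $\hat\Theta(\varepsilon)$ as $r\to0$, and (5.1) gives $\tau(\hat X')=\hat\Theta\,\tau(\hat X)$. By Proposition 4.1, the matrices $\hat\Theta(\varepsilon)^{\pm1}$ are bounded. For some $N$ and all $r\le1$,
$$\Theta(r)^{\pm1}=\hat\Theta(\varepsilon)^{\pm1}+O(r\varepsilon^{-N}).$$
So every $a\ge\max(a_0,N)$ is matched.

**Step 2. If $a>0$ is matched, so are all slightly smaller numbers.**

Choose $0\le b<a$ and lists $\beta,\beta'$ that are optimal throughout $[b,a]$. By Lemma 2.1, along a sequence $\varepsilon\to0$ we have coefficientwise limits
$$X^{\beta,\varepsilon^a}\to Y,\qquad(X')^{\beta',\varepsilon^a}\to Y',\qquad\Theta(\varepsilon^a)\to\Theta^0\in\mathrm{GL}_n .$$
By (5.1), $\tau(Y')=\Theta^0\tau(Y)$.

The coefficient of a monomial of exponent $e$ at scale $\varepsilon^a$ is $\varepsilon^{(a-b)e}$ times its coefficient at scale $\varepsilon^b$. The latter is bounded, by Lemma 2.1. Hence $Y$ and $Y'$ contain no monomials of positive exponent. They satisfy (2.1), so they are models.

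We now look at these models on large scales. For $R\ge1$, let $Y_R$ be the pullback of $RY$ by $u\mapsto(R^{w_i}u_i)$. Define $Y'_R$ in the same way, using $w'$. Each coefficient is multiplied by $R^e\le1$, and (2.1) is preserved. So the $Y_R$ and $Y_R'$ form a bounded family of models. By (3.4), the matrix with entries $R^{w_j-w_i'}\Theta^0_{ij}$ carries $\tau(Y_R)$ to $\tau(Y_R')$. By Proposition 4.1, this matrix is bounded as $R\to\infty$. Therefore
$$\Theta_{ij}^0=0\qquad\text{whenever }w_j>w_i' .$$

For these pairs $(i,j)$, inequality (5.2) is thus strict at $a$, and it persists when $a$ decreases slightly. For all other pairs, decreasing $a$ does not decrease the left side of (5.2). The same argument applies to $\Theta^{-1}$. This proves Step 2.

The matched set is closed and nonempty, so it has a least element. By Step 2 that element is $0$, which is the required contradiction. ∎

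## 6. Construction of the metric

### 6.1. Proof of Theorem A

We adapt the averaging method for proper actions [P]. Write $\mathsf G=\mathrm{GL}_n$. Let $\mathcal P$ be the cone of inner products on $\mathbb R^n$, on which $\mathsf G$ acts by pushforward.

**Lemma 6.1.** *Let $K_1\subset K_2\subset\cdots$ be compact subsets of $V$ such that each set $T_j=\{g\in\mathsf G:gK_j\cap K_j\ne\emptyset\}$ is compact. Then there is an equivariant map $q:\bigcup_j\mathsf GK_j\to\mathcal P$ whose restriction to each $K_j$ extends smoothly to $V$.*

*Proof.* Call a map on $\mathsf GK_j$ *smooth* if, for every compact $C\subset\mathsf G$, its restriction to $CK_j$ extends smoothly to $V$. We construct smooth equivariant maps $q_j$ on $\mathsf GK_j$, each extending the previous one. Fix $j$ and write $K=K_j$, $T=T_j$.

*A cutoff.* Choose a relatively compact open set $\Omega\supset T$ in $\mathsf G$. If $gK$ meets $\overline\Omega K$, then $g\in\overline\Omega T$. Hence
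$$F=\overline\Omega K\cap(\mathsf G\setminus\Omega)K=\overline\Omega K\cap(\overline\Omega T\setminus\Omega)K$$
is compact. It is disjoint from $K$, since $T\subset\Omega$. Choose $f\in C^\infty(V,[0,1])$ equal to $1$ on $K$ and to $0$ near $F$. Define $\chi=f$ on $\overline\Omega K$, and $\chi=0$ on the rest of $\mathsf GK$.

The function $\chi$ is smooth. Indeed, for compact $C$, the compact sets $\operatorname{supp}f\cap\overline\Omega K$ and $(C\setminus\Omega)K$ are disjoint. Multiply $f$ by a smooth function equal to $1$ on the first and $0$ on the second. The product equals $\chi$ on $CK$.

*Averaging.* Choose a smooth map $\tilde q:V\to\mathcal P$ that agrees with $q_{j-1}$ on the compact set $\overline\Omega TK_{j-1}$. This is possible because $\mathcal P$ is open and convex. For $j=1$, take $\tilde q$ constant. Using Haar measure, put
$$q_j(v)=\frac{\int_{\mathsf G}\chi(gv)\,g^{-1}\tilde q(gv)\,dg}{\int_{\mathsf G}\chi(gv)\,dg}. \tag{6.1}$$
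The denominator is positive, since $g\mapsto\chi(gv)$ is continuous, nonnegative, and somewhere equal to $1$. For $v\in CK$, both integrands vanish outside the compact set $\overline\Omega TC^{-1}$. So $q_j$ is smooth. It is equivariant by right invariance of Haar measure.

Finally, suppose $v\in\mathsf GK_{j-1}$ and $\chi(gv)\ne0$. Then $gv\in\overline\Omega TK_{j-1}$, so $g^{-1}\tilde q(gv)=q_{j-1}(v)$. Thus $q_j$ extends $q_{j-1}$. ∎

Let $\mathcal K_j\subset\mathcal U_j$ be the compact set of jets with all coefficients at most $j$ in absolute value and with $\max_\beta\Delta_\beta\ge1/j$. Adding zero vector fields to a frame does not change its cometric, so the sets $K_j=\tau(\mathcal K_j)$ increase. By Theorem 5.1, Lemma 6.1 applies to them. Fix the resulting map $q$ once and for all.

Given $(M,h)$ and $x\in M$, choose a chart $\psi$ centred at $x$ and set
$$G(h)_x=(d\psi_x)^*\,q\big(\tau(\psi_*h)\big).$$
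By (3.4) and equivariance, this is independent of the chart. Properties 1 and 2 follow. After adding zero vector fields, every point of $\mathcal U_m$ has a neighbourhood contained in some $\mathcal K_j$. Since $\tau$ is polynomial, property 3 follows. Using translates of a single chart, we see in particular that $G(h)$ is smooth on $M$. ∎

### 6.2. Proof of Theorem B

Let $E'$ be the $G$-orthogonal complement of $E$, and put $\bar g=g_E\oplus G|_{E'}$. Let $\pi_1,\pi_2$ be the projections onto $E,E'$, and let $\bar\nabla$ be the Levi-Civita connection of $\bar g$. The connection
$$(Y,Z)\mapsto\sum_i\pi_i\bar\nabla_Y(\pi_iZ)$$
preserves $\bar g$ and both summands. If $E=TM$, it is the Levi-Civita connection of $g_E$.

If $E$ is equiregular, with flag $E=E^1\subset E^2\subset\cdots$, grade $TM$ by the $\bar g$-orthogonal complements of $E^{i-1}$ in $E^i$. Then use the same formula with the projections of this grading. All these operations are natural and depend smoothly on finite jets. ∎

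### 6.3. A closed formula in constant rank

For structures of constant rank $m$, cutoffs can be avoided. For a coframe $\theta$ at $x$ with $\mathfrak D(\theta)\ne0$, let $h_\theta=\kappa_\theta^*h$. Regard the columns of the matrix $h_\theta$ as $n$ vector fields. They generate the same module as a frame of $h_\theta$, so
$$\nu(\theta)=\operatorname{tr}\big(\Lambda^mh_\theta(0)\big)\cdot\sum_\beta\Delta_\beta(\text{columns of }h_\theta)^2>0 .$$
Put
$$\mathcal H(\theta)=|j_0^kh_\theta|^2+\nu(\theta)^{-1}+\mathfrak D(\theta)^{-2},$$
with $\mathcal H=\infty$ where $\mathfrak D=0$. The first term is the sum of the squares of the Taylor coefficients of order $\le k$.

**Proposition 6.2.** *On structures of constant rank $m$ and step $\le s$, the formula*
$$G_x(v,v)=\int|\theta(v)|^2\,e^{-\mathcal H(\theta)}\,d\theta \tag{6.2}$$
*defines a natural Riemannian metric depending smoothly on a finite jet. The integral is over all coframes at $x$, with Haar measure.*

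*Proof.* Naturality is clear, and positivity follows from Lemmas 3.1 and 3.2. In a chart, $\mathcal H$ is a rational function of $\theta$ and of a finite jet $\xi$ of an orthonormal frame of $E$. Let $\xi$ range over a small closed ball of such jets. We claim that $\mathcal H(\xi,\theta)$ is proper on $\{\mathfrak D\ne0\}$.

On a sublevel set, $j_0^kh_\theta$ is bounded, and both factors of $\nu$ are bounded below. So some principal $m\times m$ block $(h_\theta)_{JJ}$ has determinant bounded below at $0$. The columns of $(h_\theta)_{\bullet J}(h_\theta)_{JJ}^{-1/2}$ form a frame of $h_\theta$ with bounded $k$-jet. The columns of $h_\theta$ are combinations of this frame, with coefficients whose $k$-jets are bounded. Hence the $k$-jet of this frame stays in a compact subset of $\mathcal U_m$. Since $\tau(h_\theta)=\theta\,\tau(h)$, Theorem 5.1 confines $\theta$ to a compact set. As $|\mathfrak D|$ is also bounded below, the claim follows.

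By (T3), applied to suprema over sublevel sets, every continuous semialgebraic function on $\{\mathfrak D\ne0\}$ is $O((1+\mathcal H)^N)$ for some $N$. This applies to $|\theta|$, $|\theta^{-1}|$, $1/|\mathfrak D|$ and each derivative of $\mathcal H$. So each derivative of the integrand is
$$O\big((|\theta|+|\theta^{-1}|+|\mathfrak D|^{-1})^{-N}\big)\quad\text{for every }N.$$
The integrand therefore extends smoothly by zero across $\{\mathfrak D=0\}$. The integral converges and can be differentiated in $\xi$ any number of times. ∎

## 7. Proof of Theorem C

We use the metric of §6.1.

**Part 1.** We use distance coordinates, as in the classical Myers–Steenrod theorem. Let $F:M\to M'$ be a distance-preserving homeomorphism, and let $p\in M$. Apply (T1) to small balls about $p$ and $F(p)$. The set $\Sigma_p\cap F^{-1}(\Sigma_{F(p)})$ is open and nonempty. On it, $y\mapsto\lambda(y)$ is a smooth right inverse of $\exp_p$, so it has open image. Choose points $y_1,\dots,y_n$ in this set with the $\lambda(y_i)$ independent.

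The functions $f_i=\frac12\operatorname{dist}(\cdot,y_i)^2$ form a chart near $p$. The functions $f_i\circ F^{-1}=\frac12\operatorname{dist}(\cdot,F(y_i))^2$ are smooth near $F(p)$. Thus $F^{-1}$ is smooth, and by symmetry so is $F$.

For smooth $f$ we have
$$h_x(df,df)^{1/2}=\limsup_{y\to x}\frac{|f(y)-f(x)|}{\operatorname{dist}(x,y)} .$$
Hence $F_*h=h'$, and then $F_*G(h)=G(h')$ by naturality. The converse is immediate.

**Part 2.** Formal isometry means that $\varphi^*h'-h$ vanishes to infinite order at $p$, for some local diffeomorphism $\varphi$ with $\varphi(p)=p'$. Suppose this holds. Near $p$, the jets of frames of $h$ and $\varphi^*h'$ lie in a common $\mathcal K_j$. So both metrics are obtained by applying one smooth function to the $k$-jets of the cometrics. They have the same Taylor series at $p$, and the curvature invariants agree.

Conversely, suppose the curvature invariants agree. By Weyl's theorem, complete contractions span the polynomial $\mathrm O(n)$-invariants of any finite collection of tensors. Polynomial invariants separate the orbits of a compact group. So for each $N$ there is a linear isometry $T_pM\to T_{p'}M'$ matching $\nabla^iR$ and $\nabla^ih$ for all $i\le N$. By compactness of $\mathrm O(n)$, one isometry matches them for all $i$. These tensors determine the Taylor series of $G$ and $h$ in Riemannian normal coordinates. The germs are therefore formally isometric.

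The analytic statement is Proposition 3.3(3). ∎

## 8. What cannot be improved

**Proposition 8.1.** *Consider natural rules $h\mapsto G(h)$ on rank two structures in dimension three, with $G(h)_x$ depending only on the germ of $h$ at $x$.*

1. *A rule of order $k$ defined for step $\le s$, where $s\ge2$, has $k\ge s-1$.*
2. *No rule defined for all steps is continuous under $C^\infty$ convergence of frames.*
3. *No rule defined for step $\le3$ satisfies $\operatorname{vol}G(c^{-2}h)=c^\mu\operatorname{vol}G(h)$ for all $h$ and all $c>0$, with a fixed $\mu$.*

*Proof.* Consider the frames $(\partial_x,\ \partial_y+f(x)\partial_z)$. Let $\gamma(f)$ be the value of $G(\partial_z,\partial_z)$ at the origin. Rescaling $z$ gives
$$\gamma(f/\varepsilon)=\varepsilon^2\gamma(f).$$

For part 1, the functions $x^{s-1}$ and $2x^{s-1}$ give structures of step $\le s$ with the same $(s-2)$-jet and different values of $\gamma$.

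For part 2, continuity gives, for each integer $l\ge2$,
$$\gamma(x+x^l/\varepsilon)=\varepsilon^2\gamma(\varepsilon x+x^l)\to0\qquad(\varepsilon\to0).$$
Choose $\varepsilon_l$ making this less than $1/l$. Let $\chi$ be a compactly supported smooth function equal to $1$ near $0$. Put $f_l=x+\chi(x/\eta_l)\,x^l/\varepsilon_l$, with $\eta_l$ so small that $\|f_l-x\|_{C^{l-1}}<1/l$. Then $f_l\to x$ in $C^\infty$, while $\gamma(f_l)<1/l$ by locality. Hence $\gamma(x)=0$, which is impossible.

For part 3, take $f=x^l$. The dilation $(x,y,z)\mapsto(cx,cy,c^{l+1}z)$ pulls $h$ back to $c^{-2}h$. Evaluating the volume at the origin gives $\mu=l+3$. This cannot hold for both $l=1$ and $l=2$. ∎
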